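# The Frobenius structure conjecture for all smooth log Calabi–Yau pairs with maximal boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mandel proved the Frobenius structure conjecture of Gross–Hacking–Keel for cluster varieties. We prove it for every smooth projective variety with a normal crossings anticanonical divisor that has a zero-dimensional stratum. The interior need not be affine, contain a torus, or be rational. The new point is nondegeneracy of the trace form on the mirror algebra. We deduce it by showing that the mirror family has rational singularities.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $0$. A *maximal pair* $(Y,D)$ is a smooth connected projective variety $Y$ of dimension $n\ge1$ with a reduced normal crossings divisor $D\in|-K_Y|$ that has a zero-dimensional stratum. It is *simplicial* if $D$ has simple normal crossings and every nonempty intersection of components is connected.

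Every maximal pair has a simplicial toric blow-up $\nu:(\tilde Y,\tilde D)\to(Y,D)$, obtained by blowing up smooth boundary strata. Let $B(\mathbb Z)$ be the set of integer points of the cone over the dual complex of $\tilde D$.

Let $k[[\mathrm{NE}(Y)]]$ be the ring of formal sums of effective numerical curve classes, topologized by degree. Put
$$\mathcal A=\Big\{\sum_{p\in B(\mathbb Z)}a_p\vartheta_p:\ a_p\in k[[\mathrm{NE}(Y)]],\ a_p\to0\Big\}.$$
For $s\ge2$ define continuous multilinear functions on $\mathcal A$ by
$$\langle\vartheta_{p_1},\dots,\vartheta_{p_s}\rangle=\sum_{\beta\in \mathrm{NE}(\tilde Y)}z^{\nu_*\beta}\int \mathrm{ev}_{\rm out}^*[\mathrm{pt}]\,\psi_{\rm out}^{s-2}.$$
The integral is over the virtual class of genus $0$ stable log maps of class $\beta$ with contact orders $p_1,\dots,p_s,0$. Put $\langle\vartheta_p\rangle=\langle\vartheta_p,\vartheta_0\rangle$. These are the $s$-point functions of [M], by [M, Remark 1.4] and [AW].

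**Theorem A.** *Let $(Y,D)$ be any maximal pair.*

1. *The two-point function is nondegenerate: if $f\in\mathcal A$ and $\langle f,\vartheta_q\rangle=0$ for all $q$, then $f=0$.*
2. *There is a unique continuous associative $k[[\mathrm{NE}(Y)]]$-bilinear product $*$ on $\mathcal A$ such that*
$$\langle\vartheta_{p_1},\dots,\vartheta_{p_s}\rangle=\langle\vartheta_{p_1}*\dots*\vartheta_{p_s}\rangle\quad\text{for all } s.\tag{1.1}$$
*The cases $s=2,3$ determine it. It is commutative with unit $\vartheta_0$.*
3. *If the boundary of some toric blow-up supports an effective ample divisor, then $*$ preserves $\bigoplus_p k[\mathrm{NE}(Y)]\vartheta_p$.*

This is the Frobenius structure conjecture [GHK, Conjecture 0.8], in the form [M, Conjecture 1.3], for all smooth projective $Y$.

### Previous results

- Mandel [M] proved the conjecture for cluster log pairs.
- Keel and Yu [KY] proved a naive counting version for affine log Calabi–Yau varieties containing a dense torus.
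- Argüz and Bousseau [AB] proved it for a class of blow-ups of toric varieties along hypersurfaces in the boundary.
- Gross and Siebert [GS1] constructed an associative product in general, and Johnston [J1, J2] proved that it satisfies (1.1). This is the "weak" conjecture. It leaves nondegeneracy and uniqueness open, as noted in [J1, §1].
- Budur [Bu, Theorem 1.9] recently proved nondegeneracy at $z^\beta=1$ without a torus. He assumes that $D$ supports an ample divisor and that his loop mirror is smooth.

Our contribution to Theorem A is part (1), and hence uniqueness, with none of these hypotheses.

The theorem covers irrational varieties. Here is an example of the kind studied in [Ka]. Take a smooth quartic threefold with hyperplane section $u_0u_1u_2u_3+u_1^4+u_2^4+u_3^4=0$. Blow up the triple point of the section. Then blow up, in turn, two of the three lines in which the exceptional plane meets the strict transform. With the reduced preimage of the section, this is a maximal pair. It is irrational by Iskovskikh–Manin.

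We do not treat the orbifold points allowed in [M], or the compactifications with $K_Y+D\not\sim0$ allowed in [KY].

### Singularities of the mirror

Let $(Y,D=\sum_{i\in I}D_i)$ be simplicial. Fix an ample divisor $H$, a field $K\supset k$ and a character $\chi:N_1(Y)\to K^\times$. Let $R$ be the $t$-adic completion of $\bigoplus_pK[t]\vartheta_p$, with the specialized Gross–Siebert product
$$\vartheta_p\vartheta_q=\sum_{r,\beta}N^\beta_{pqr}\,\chi(\beta)\,t^{H\cdot\beta}\,\vartheta_r .$$
Let $\operatorname{Tr}:R\to K[[t]]$ be the coefficient of $\vartheta_0$. Let $x_i$ be the theta function of $D_i$, and let $S$ be the completion of $R$ at $\mathfrak m=(t,x_i:i\in I)$.

**Theorem B.** *There is a nonzero $\Delta\in\mathbb Q[N_1(Y)]$ with nonnegative coefficients, depending only on $(Y,D,H)$, such that the following hold whenever $\Delta(\chi)\neq0$.*

1. *$S$ is a normal Gorenstein domain with rational singularities: $\pi_*\omega_X=\omega_S$ for every projective resolution $\pi:X\to\operatorname{Spec}S$.*
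2. *For each nonzero $f\in R$ there is $q$ with $\operatorname{Tr}(f\vartheta_q)\ne0$.*

**Corollary C.** *In the situation of Theorem A(3), let $X_\chi$ be the fibre of the mirror family over $\chi\in\operatorname{Hom}(N_1(Y),k^\times)$. For general $\chi$, and for $\chi=1$, it is a normal Gorenstein variety with canonical singularities, and its trace form is nondegenerate.*

For their non-archimedean mirror of an affine variety, Keel, White and Yu prove that such fibres are log canonical, and conjecture that they are canonical [KWY, §1].

### Method

The ring $R$ deforms a Stanley–Reisner ring. In §3 we give a criterion for such a deformation to have rational singularities. It has one finite-order condition for each boundary stratum, and is proved by reduction to characteristic $\ell$. In §§4–5 we verify these conditions using rational curves of minimal degree on the strata, whose virtual counts are positive. In §6 a de Rham argument turns rationality into nondegeneracy.

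The use of Artin approximation follows Peskine–Szpiro and Hochster. The use of minimal rational curves follows Mori. Lemma 4.1(b) is the freeness argument of Keel and Yu, also used in [M, §6].

## 2. The mirror algebra

Until §7, $(Y,D)$ is simplicial. Let $\Sigma$ be the complex of subsets $\tau\subset I$ with $D_\tau=\bigcap_{i\in\tau}D_i\neq\emptyset$, where $D_\emptyset=Y$. Let $\partial_\tau$ be the induced boundary of $D_\tau$. Faces with $n$ elements are *facets*, and faces with $n-1$ elements are *ridges*.

We have $B(\mathbb Z)=\{p\in\mathbb N^I:\operatorname{supp}p\in\Sigma\}$. Write
$$x_\tau=\prod_{i\in\tau}x_i,\qquad \mathfrak p_\tau=(t,\ x_i:i\notin\tau),\qquad O_N=K[t]/t^N,\qquad R_N=R/t^N.$$
The Stanley–Reisner ring is $K[\Sigma]$, and its completion at the origin is $K[[\Sigma]]$. For $W=\sum a_iD_i$ put $W(p)=\sum a_ip_i$.

**Lemma 2.1.** *If $c=n-|\tau|>0$, then $(D_\tau,\partial_\tau)$ is a maximal pair, and the link of $\tau$ has the rational homology of a $(c-1)$-sphere.*

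*Proof.* The dual complex is pure [KX, Theorem 2], so the first claim follows by adjunction. Every stratum is therefore rationally connected [KX, Proposition 19], and its structure sheaf has no higher cohomology. By Mayer–Vietoris, $H^*(\partial_\tau,\mathcal O)$ is the cohomology of the link. Now apply Serre duality and the sequence $0\to\omega_{D_\tau}\to\mathcal O_{D_\tau}\to\mathcal O_{\partial_\tau}\to0$. ∎

Thus each ridge lies in two facets, any two facets containing $\tau$ are connected through ridges containing $\tau$, and $\Sigma$ is orientable. Fix an orientation. The Stanley–Reisner ring is Gorenstein in characteristic $0$ and in all large characteristics [BH, Chapter 5]. Also, Assumptions 1.1 of [GS2] hold.

We use the following known results.

**(G1) The algebra** [GS1, §1; J2, Theorem 1.3]. The numbers $N^\beta_{pqr}\in\mathbb Q$ define a commutative associative product with unit $\vartheta_0$. If $N^\beta_{pqr}\neq0$, then $\beta$ is effective and
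$$p_i+q_i-r_i=D_i\cdot\beta\quad(i\in I).\tag{2.1}$$
We have $R_1=K[\Sigma]$, with $\vartheta_p=x^p$. Before specialization, the $\vartheta_0$-coefficient of $\vartheta_{p_1}\cdots\vartheta_{p_s}$ is $\langle\vartheta_{p_1},\dots,\vartheta_{p_s}\rangle$.

**(G2) The structure constants** [GS1, §3]. Fix any point $\zeta$ in the open stratum of $D_{\operatorname{supp}r}$. Consider genus $0$ stable punctured maps $f:(C,\xi_1,\xi_2,\xi_{\rm out})\to Y$ of class $\beta$, with contact orders $p,q,-r$. Their moduli stack has a logarithmic evaluation map at $\xi_{\rm out}$ to a log stack $\mathscr P(Y,r)$.

Let $\mathscr M_\beta$ be its fine saturated base change along a morphism $B\mathbb G_m^\dagger\to\mathscr P(Y,r)$ that lies over $\zeta$ and is given by $r$ on ghost sheaves. It is a proper Deligne–Mumford stack of virtual dimension $0$. Its obstruction theory, relative to a pure-dimensional stack, has tangent and obstruction spaces
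$$H^j\big(C,f^*T_Y(-\log D)(-\xi_{\rm out})\big),\qquad j=0,1.$$
Then $N^\beta_{pqr}=\deg[\mathscr M_\beta]^{\rm vir}$.

**(G3) Charts** [GS2, Theorems B and C; GHS, §§2.2–2.4, 3.3–3.5]. For each $N$, the canonical wall structure gives a finite rational polyhedral subdivision of the cones $\mathbb R_{\ge0}^\sigma$, $\sigma\in\Sigma$. Its maximal cones are called chambers. A chamber $\mathfrak u$ in a facet $\sigma$ gives an isomorphism
$$\epsilon_{\mathfrak u}:R_N[x_\sigma^{-1}]\to O_N[\mathbb Z^\sigma]=O_N[w_i^{\pm1}:i\in\sigma].$$
Modulo $t$ it sends $x_i$ to $w_i$ for $i\in\sigma$. It sends $\vartheta_p$ to the sum of the final monomials of the broken lines with asymptotic direction $p$ that end at a general point of $\mathfrak u$. These data are compatible as $N$ grows, and are specializations of data independent of $\chi$. Adjacent charts are related as follows.

- **(i)** Suppose two chambers in $\sigma$ are adjacent along a hyperplane $\lambda^\perp$. Then the charts differ by $w^m\mapsto w^mh^{\lambda(m)}$, where $h$ is a unit of $O_N[\mathbb Z^\sigma\cap\lambda^\perp]$.
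- **(ii)** Suppose $\mathfrak u,\mathfrak u'$ lie in different facets $\rho\cup\{i\},\rho\cup\{i'\}$ and are adjacent along the ridge $\rho$. Then
$$R_N[x_\rho^{-1}]=O_N[\mathbb Z^\rho][Z,Z']/(ZZ'-t^\kappa h),$$
where $\kappa=H\cdot D_\rho$ and $h$ is a unit of $O_N[\mathbb Z^\rho]$. Both charts are the identity on $O_N[\mathbb Z^\rho]$, and $\epsilon_{\mathfrak u}(Z)=w_i$, $\epsilon_{\mathfrak u'}(Z')=w_{i'}$.

**Lemma 2.2.** *Let $\mathfrak u$ be a chamber in $\sigma$.*

*(a) If $m\in\mathfrak u\cap\mathbb Z^\sigma$, the $w^m$-coefficient of $\epsilon_{\mathfrak u}(f)$ is the $\vartheta_m$-coefficient of $f\in R_N$.*

*(b) There is $M$, independent of $p$ and $\chi$, such that every exponent $m$ of $\epsilon_{\mathfrak u}(\vartheta_p)$ satisfies $|m_i-p_i|\le M$ for $i\in\sigma$.*

*Proof.* (a) Broken lines have nonzero exponents, and $\vartheta_0=1$. Trace a broken line with final exponent $m$ backwards from its endpoint. It runs in direction $m$ and never leaves the interior of $\mathfrak u$. So it is straight, with asymptotic direction $m$ and coefficient $1$.

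(b) By (2.1), $x^p-\vartheta_p$ is a combination of terms $t^{H\cdot\beta}\vartheta_{p-(D_i\cdot\beta)_i}$ with $\beta\neq0$ effective. Inverting this relation expresses $\vartheta_p$ in monomials $x^{p-(D_i\cdot\beta)_i}$ with $H\cdot\beta<N$. There are finitely many such effective $\beta$.

Write $\epsilon_{\mathfrak u}(x_i)=w_i(1+tg_i)$ for $i\in\sigma$, and $\epsilon_{\mathfrak u}(x_i)=tg_i$ otherwise. An exponent of $\epsilon_{\mathfrak u}(x^a)$ differs from $(a_i)_{i\in\sigma}$ by a sum of fewer than $N$ exponents of the $g_i$. ∎

## 3. A criterion for rational singularities

This section uses only Lemma 2.1 and the fact that $R$ is a $t$-adically complete flat deformation of $K[\Sigma]$.

Let $\tau$ be a face with $c=n-|\tau|>0$. Let $L$ be a Noetherian $\mathbb Z[t,x]$-algebra in which $x_\tau$ is invertible, while $t$ and all $x_\alpha$ with $\alpha\notin\Sigma$ are nilpotent. The Čech complex of $(x_i)_{i\notin\tau}$ has nonzero summands only for faces containing $\tau$. After adjusting signs by the orientation, it gives
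$$H^c_{\mathfrak p_\tau}(L)=\Big(\bigoplus_{\text{facets }\sigma\supset\tau}L[x_\sigma^{-1}]\Big)\Big/\sim.\tag{3.1}$$
Here $\sim$ identifies the two images of each element of $L[x_\rho^{-1}]$, for every ridge $\rho\supset\tau$.

Let $\eta$ be the class of $1$ in any one summand. It does not depend on the summand, and is compatible with ring maps. Consider the condition
$$\mathfrak p_\tau\,\eta\not\subset tL\eta.\tag{$*$}$$

**Proposition 3.1.** *Suppose that for every nonmaximal face $\tau$, including $\emptyset$, there is $N$ such that $(R_N)_{\mathfrak p_\tau}$ satisfies $(*)$. Then Theorem B(1) holds for $S$.*

We first prove the analogue in positive characteristic.

**Lemma 3.2.** *Let $\mathbb F$ be a finite field of characteristic $\ell$ over which the Stanley–Reisner ring is Gorenstein. Let $S'$ be a quotient of $\mathbb F[[t,x]]$ on which $t$ is a nonzerodivisor, with $S'/t=\mathbb F[[\Sigma]]$. Suppose $(S'/t^N)_{\mathfrak p_\tau}$ satisfies $(*)$ for every nonmaximal $\tau$. Then $S'$ is $F$-rational.*

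*Proof.* The ring $S'$ is reduced, Gorenstein and $F$-finite. Its test ideal $\mathfrak a$ has two standard properties [HT]:

- It is preserved by every map in $\operatorname{Hom}(F_*S',S')$.
- For each prime $\mathfrak p$, the ideal $\mathfrak aS'_{\mathfrak p}$ is the annihilator of $0^*$, the tight closure of zero in the top local cohomology of $S'_{\mathfrak p}$.

Suppose $S'$ is not $F$-rational, so that $\mathfrak a\ne S'$.

Let $\phi$ be the Frobenius splitting of $\mathbb F[[\Sigma]]$ that sends $x^a$ to $x^{a/\ell}$ if $\ell$ divides $a$, and to $0$ otherwise. Since $F_*S'$ is maximal Cohen–Macaulay, $\operatorname{Ext}^1(F_*S',S')=0$. So $\phi$ lifts to $S'$, and preserves the image $\bar{\mathfrak a}$ of $\mathfrak a$ in $\mathbb F[[\Sigma]]$.

Suppose $x^a$ occurs in $h\in\bar{\mathfrak a}$, and put $\alpha=\operatorname{supp}a$. For $\ell^e>\max a_i$, the element $\phi^e(x_\alpha^{\ell^e}x^{-a}h)$ is $x_\alpha$ times a unit. Hence $\bar{\mathfrak a}$ is generated by squarefree monomials.

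A minimal prime of $\mathfrak a+(t)$ is therefore some $\mathfrak p=\mathfrak p_\tau$, and in $G=S'_{\mathfrak p}$ we have
$$\mathfrak aG+tG=\mathfrak pG.\tag{3.2}$$
The face $\tau$ is not a facet, since otherwise $G$ would be regular and $\mathfrak aG=G$.

As $G$ is Cohen–Macaulay of dimension $c+1$, the connecting maps
$$\delta_j:H^c_{\mathfrak p}(G/t^j)\to H^{c+1}_{\mathfrak p}(G)$$
are injective. Modulo $t$, the class $\eta$ is killed by $\mathfrak p$. Indeed, for $i\notin\tau$ we can represent $\eta$ on a facet not containing $i$, where $x_i=0$. So $\delta_1(\eta)$ lies in the socle. The socle is one-dimensional, so it is contained in the nonzero submodule $0^*$.

The Frobenius map $G/t\to G/t^{\ell^e}$ sends $1$ to $1$. By naturality of connecting maps,
$$F^e\delta_1(\eta)=\delta_{\ell^e}(\eta).$$
Since $0^*$ is Frobenius stable, $\mathfrak a$ kills $\eta$ modulo $t^{\ell^e}$ for every $e$, and hence modulo $t^N$. By (3.2), this gives $\mathfrak p\eta\subset tG\eta$, contradicting $(*)$. ∎

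*Proof of Proposition 3.1.* If $(*)$ holds for $N$, it holds for all larger $N$. Fix one $N$ that works for all $\tau$. The ring $S$ is reduced and Gorenstein, because $S/t$ is.

**Step 1: equations.** Let $m_j$ be the monomial generators of the Stanley–Reisner ideal. Write $R=K[x][[t]]/(F_j)$ with $F_j\equiv m_j\pmod t$. Then $S=K[[t,x]]/(F_j)$. Write $F_j=P_j+t^NF_j'$ with $P_j\in K[t,x]$.

Put $m_{ij}=\operatorname{lcm}(m_i,m_j)$. Flatness gives identities
$$\frac{m_{ij}}{m_i}F_i-\frac{m_{ij}}{m_j}F_j=t\sum_hG_{ijh}F_h.\tag{3.3}$$
Conversely, over any field, such identities imply that $t$ is a nonzerodivisor modulo $(F_j)$, since they lift a generating set of relations among the $m_j$.

Choose integer linear forms $y_1,\dots,y_n$ that form a system of parameters of $\mathbb Q[\Sigma]$. Choose $v\in\mathbb Z[x]$ generating the socle of $\mathbb Q[\Sigma]/(y)$. Then
$$\upsilon=[v/(ty_1\cdots y_n)]$$
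generates the socle of $H^{n+1}_{\mathfrak m}(S)$.

Let $\Lambda\subset K$ be a finitely generated ring containing the coefficients of the $P_j$. Invert an integer in $\Lambda$ so that, over every field to which $\Lambda$ maps, the Stanley–Reisner ring is Gorenstein, $y$ is a system of parameters, and $v\notin(y)$.

By a *model* we mean a ring
$$S'=\mathbb F[[t,x]]/(P_j+t^NF_j'')$$
on which $t$ is a nonzerodivisor. Here $\Lambda\to\mathbb F$ is a map to a finite field, and the $F_j''$ are arbitrary power series. The class $\upsilon$ is nonzero for every model.

**Step 2: after localizing $\Lambda$, every model is $F$-rational.** Fix a nonmaximal $\tau$, and put $\mathfrak p=\mathfrak p_\tau$ and $A=\Lambda[t,x][x_\tau^{-1}]/(t^N,P_j)$.

Choose integer linear forms $l_1,\dots,l_c$ that form a system of parameters for the Stanley–Reisner ring of the link over $\mathbb Q$. After inverting an integer, $(l)$ has radical $\mathfrak p$ in $A$. So $\eta=[u/(l_1\cdots l_c)^e]$ for some $u\in A$ and some $e$. Put
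$$\mathfrak i=(tu,l_1^e,\dots,l_c^e)\ \subset\ \mathfrak j=\mathfrak pu+(l_1^e,\dots,l_c^e).$$

Let $L$ be a Cohen–Macaulay local $A$-algebra with system of parameters $l$. Then $L/(l_1^e,\dots,l_c^e)$ embeds in $H^c_{\mathfrak p}(L)$, with $u\mapsto\eta$. So $(*)$ for $L$ means $\mathfrak iL\neq\mathfrak jL$.

By hypothesis, $(\mathfrak j/\mathfrak i)_{\mathfrak p}\ne0$. Thus the support of $\mathfrak j/\mathfrak i$ contains the whole irreducible set $V(\mathfrak p)=\operatorname{Spec}\Lambda[\mathbb Z^\tau]$. By generic freeness we may assume that $A/\mathfrak j$ is flat over $\Lambda$. Then
$$\mathfrak jA_{\mathbb F}/\mathfrak iA_{\mathbb F}=(\mathfrak j/\mathfrak i)\otimes_\Lambda\mathbb F,$$
and this is nonzero at $\mathfrak p$. For a model $S'$, the ring $(S'/t^N)_{\mathfrak p}$ is Cohen–Macaulay and faithfully flat over $(A_{\mathbb F})_{\mathfrak p}$. So it satisfies $(*)$. Do this for each $\tau$ and apply Lemma 3.2.

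**Step 3: no blow-up kills $\upsilon$.** Let $\pi:X\to\operatorname{Spec}S$ be the blow-up of an ideal $(b_1,\dots,b_a)$ with $b_1\ne0$. Suppose $\upsilon$ is killed by
$$H^{n+1}_{\mathfrak m}(S)\to H^{n+1}_{\mathfrak m}(R\pi_*\mathcal O_X).\tag{3.4}$$
Write $b_1=t^eb$ with $b\notin tS$, and lift $b,b_2,\dots,b_a$ to $K[[t,x]]$.

The map (3.4) is computed by the double Čech complex of the standard charts of the blow-up and the sequence $(t,y)$. This complex is functorial in the ring and commutes with filtered colimits. So $\upsilon$ is already killed over $Q/(F_j)$ for some finitely generated $\Lambda[t,x]$-subalgebra $Q\subset K[[t,x]]$ containing the lifts, the $F'_j$ and the $G_{ijh}$. It is then killed over every $Q/(F_j)$-algebra.

By Artin approximation [Ar, Theorem 1.10], there is a $\Lambda[t,x]$-homomorphism from $Q$ to the ring of algebraic power series over $K$ that agrees with the inclusion to any prescribed order. Its image lies in $\Lambda'[[t,x]]$ for a finitely generated ring $\Lambda'\supset\Lambda$, because an étale neighbourhood of the origin descends to such a ring.

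Choose the order so that one nonzero coefficient $\gamma$ of the image of $b$ in $K[[\Sigma]]$ is unchanged. Reduce modulo a maximal ideal of $\Lambda'[\gamma^{-1}]$. By (3.3) we obtain a model $S'$. In it $b_1\ne0$, and the blow-up of $(b_1,\dots,b_a)$ kills the nonzero class $\upsilon$.

But an excellent $F$-rational local ring is a normal domain and is pseudo-rational [Sm]. In particular, (3.4) is injective for every blow-up of a nonzero ideal of $S'$. This contradicts Step 2.

**Step 4: conclusion.** By Step 3, (3.4) is injective on the socle, so it is injective. Apply this to a blow-up that resolves $\operatorname{Spec}S$, which exists by Hironaka's theorem (see [T]). By local and Grothendieck duality [LT, §4], the trace $\pi_*\omega_X\to\omega_S$ is surjective.

Thus $\omega_S\cong S$ is a module over the normalization of $S$. So $S$ is normal, and is a domain since it is local. Every projective resolution is now a blow-up, and the same argument applies to it. ∎

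## 4. Minimal rational curves on the strata

**Lemma 4.1.** *Let $Z$ be a smooth connected projective variety, $\partial\in|-K_Z|$ a nonzero simple normal crossings divisor, and $H$ ample. There is $d\ge1$ such that the following hold for a general point $\zeta\in Z\setminus\partial$.*

*(a) Every nonconstant $g:\mathbb P^1\to Z$ through $\zeta$ has $H$-degree at least $d$.*

*(b) If such a map has degree $d$ and $\#g^{-1}(\partial)\le2$, then $g^*T_Z(-\log\partial)$ is trivial and $\#g^{-1}(\partial)=2$.*

*(c) A map as in (b) exists.*

*Proof.* The variety $Z$ is uniruled [MM]. Let $d$ be the least degree of a dominating family of rational curves. Then (a) holds, and some map of degree $d$ passes through $\zeta$.

(b) The maps of degree $d$ with $g^{-1}(\partial)\subset\{0,\infty\}$ form a constructible set. Partition it into finitely many smooth varieties $T$. By generic smoothness, we may assume that $\zeta$ is not a critical value of any evaluation map $T\times\mathbb G_m\to Z$.

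Given $g$ as in (b), reparametrize it so that it belongs to some $T$ and $g(1)=\zeta$. Tangent vectors to $T$, and the Euler vector field of $\mathbb G_m$, give global sections of $g^*T_Z(-\log\partial)$. These span the fibre at $1$. A generically globally generated bundle of degree $0$ on $\mathbb P^1$ is trivial. If $\#g^{-1}(\partial)\le1$, then $dg$ gives a nonzero map from $T_{\mathbb P^1}(-\log\mathrm{pt})=\mathcal O(1)$ to this trivial bundle, which is impossible.

(c) Let $\mathcal H$ be an irreducible component of the space of degree $d$ maps with $g(\infty)=\zeta$. Put $e=\deg g^*\partial$. Deformation theory gives
$$\dim\mathcal H\ge h^0(g^*T_Z(-1))-h^1(g^*T_Z(-1))=e.$$
Let $\mu(g)$ be the monic polynomial on $\mathbb A^1$ with divisor $g^*\partial$. By (b), $\mu$ maps $\mathcal H$ to the open set $U\subset\mathbb A^e$ of polynomials with at least two distinct roots.

We claim that $\mu:\mathcal H\to U$ is proper. Let $g$ be a point of $\mathcal H$ over the fraction field of a discrete valuation ring $V$ with residue field $k$, and suppose $\mu(g)\in U(V)$. We may pass to finite extensions of $V$.

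Consider the limit of $g$ as a stable map with the one marked point $\infty$. It has a nonconstant component through $\zeta$. By (a), all other components are contracted, and stability then excludes them. So there is an affine substitution $\varphi(u)=au+b$ over the fraction field such that $g\circ\varphi$ extends over $V$.

By (b), the roots of $\mu(g\circ\varphi)$ are integral and not all congruent. The same holds for the roots of $\mu(g)$. Since $\varphi$ maps the first set onto the second, $a$ is a unit and $b$ is integral. Hence $g$ extends over $V$, proving the claim.

By the rigidity lemma, $\mathcal H$ contains no complete curve: a family of maps over a complete curve that is constant at $\infty$ is constant. So $\mu$ is finite, and the dimension bound makes it surjective. Choose $g$ such that $\mu(g)$ has exactly two distinct roots. ∎

Apply the lemma to $(D_\tau,\partial_\tau)$ for a nonmaximal face $\tau$. We get $d$, $\zeta$ and $g$, with $g^{-1}(\partial_\tau)=\{\xi_1,\xi_2\}$ and $g(\xi_{\rm out})=\zeta$. For $a,b\in\mathbb Z^\tau$ with large entries, define $p,q,r\in B(\mathbb Z)$ by
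$$\begin{aligned}
&g^*D_i=p_i\xi_1+q_i\xi_2,\quad r_i=0&&(i\notin\tau),\\
&p_i=a_i,\quad q_i=b_i,\quad r_i=a_i+b_i-\deg g^*\mathcal O(D_i)&&(i\in\tau).
\end{aligned}$$
Note that $p\notin\mathbb Z^\tau$.

**Proposition 4.2.** *Suppose all entries of $a,b$ are sufficiently large. Then $N^\beta_{pqr}=0$ if $H\cdot\beta<d$, and $N^\beta_{pqr}\ge0$ if $H\cdot\beta=d$. The inequality is strict for $\beta=g_*[\mathbb P^1]$.*

*Proof.* Use the point $\zeta$ in (G2). Let $f:C\to Y$ underlie a point of $\mathscr M_\beta$, with $H\cdot\beta\le d$.

We use the balancing condition [ACGS, §2]: the degree of $f^*\mathcal O(D_i)$ on a component is the sum of the $i$-th outgoing contact orders at its special points.

Take a node on the path from $\xi_{\rm out}$ to $\xi_1$, oriented away from $\xi_{\rm out}$. Let $\beta'$ be the class of the subcurve beyond it. For $i\in\tau$, balancing shows that its $i$-th contact order is at least $a_i-D_i\cdot\beta'$. This is positive, because $a_i$ is large and there are only finitely many effective classes of degree at most $d$. So the component just beyond the node maps into $D_i$. The component containing $\xi_{\rm out}$ also maps into $D_i$, because $-r_i<0$. Hence the whole path maps into $D_\tau$.

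Now $f(\xi_{\rm out})=\zeta$ and $f(\xi_1)\in\partial_\tau$. So the path has a first nonconstant component $C_0$, and $C_0$ passes through $\zeta$. By Lemma 4.1(a), $H\cdot\beta=d$ and every other component of $C$ is contracted.

By balancing, each point of $C_0$ mapping to $\partial_\tau$ is either $\xi_1$ or $\xi_2$, or the attaching point of a contracted tree containing one of them. So there are at most two such points. Lemma 4.1(b) and the sequence
$$0\to\mathcal O^{\oplus|\tau|}\to T_Y(-\log D)|_{D_\tau}\to T_{D_\tau}(-\log\partial_\tau)\to0$$
show that $f^*T_Y(-\log D)$ is trivial on $C_0$. It is then trivial on the tree $C$.

The tangent and obstruction spaces in (G2) therefore vanish. So the virtual class of $\mathscr M_\beta$ is its fundamental class, whose degree is positive whenever $\mathscr M_\beta\ne\emptyset$.

It remains to lift $g$ to a point of $\mathscr M_\beta$. Work over the standard log point, and place the single tropical vertex at $r$, with legs $p,q,-r$. A punctured enhancement of $g$ is then a choice of isomorphisms
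$$g^*\mathcal O(D_i)\cong\mathcal O(p_i\xi_1+q_i\xi_2-r_i\xi_{\rm out})$$
respecting the distinguished sections. For $i\notin\tau$, the definition of $p_i,q_i$ provides one. For $i\in\tau$, both sections are zero and the degrees agree, so an isomorphism exists and can be rescaled freely.

The evaluation map to $\mathscr P(Y,r)$ agrees with the constraint on the underlying point and on ghost sheaves. The two morphisms therefore differ by an element of $(k^\times)^\tau$. Rescaling the isomorphisms for $i\in\tau$ removes this difference. ∎

## 5. Proof of Theorem B(1)

Fix a nonmaximal $\tau$, take $d$ as in §4, and put $N=d+1$. Choose a cone $\mathfrak c\subset\mathbb R^\tau_{\ge0}$ of dimension $|\tau|$ in the subdivision of (G3). Choose $a,b$ so deep in $\mathfrak c$ that:

- Proposition 4.2 applies and $r\in\mathfrak c$;
- every $m\in\mathbb Z^\tau$ with all $|m_i-a_i|\le M$ lies in $\mathfrak c$, where $M$ is as in Lemma 2.2(b).

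For $\tau=\emptyset$ there is nothing to choose. These choices are independent of $\chi$. Define
$$\Delta_\tau=\sum_{H\cdot\beta=d}N^\beta_{pqr}z^\beta,\qquad \Delta=\prod_{\tau\text{ nonmaximal}}\Delta_\tau.$$
By Proposition 4.2, $\Delta$ is nonzero with nonnegative coefficients. Assume $\Delta(\chi)\ne0$. By Proposition 3.1, it suffices to prove $(*)$ for $L=(R_N)_{\mathfrak p_\tau}$.

**A partial trace.** Let $\sigma\supset\tau$ be a facet, and let $\mathfrak u\supset\mathfrak c$ be a chamber in $\sigma$. Define
$$\operatorname{Tr}_\tau:R_N[x_\sigma^{-1}]\to O_N[\mathbb Z^\tau]$$
by applying $\epsilon_{\mathfrak u}$ and keeping only the terms with exponent in $\mathbb Z^\tau$.

This is independent of $\mathfrak u$. Any two such chambers are connected across hyperplanes $\lambda^\perp$ containing $\mathfrak c$, hence containing $\mathbb Z^\tau$. By (G3)(i), each crossing fixes $w^m$ when $\lambda(m)=0$, and always preserves the value of $\lambda$ on exponents.

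The maps for two facets adjacent along a ridge $\rho\supset\tau$ agree on $R_N[x_\rho^{-1}]$. Indeed, in (G3)(ii) they agree on $O_N[\mathbb Z^\rho]$, and both kill $w^mZ^j$ and $w^mZ'^j$ for $j>0$.

**A coefficient field.** The same formulas show that the monomials $w^m$, $m\in\mathbb Z^\tau$, glue to functions on the complement of the codimension-two strata in $\operatorname{Spec}R_N[x_\tau^{-1}]$. This scheme is Cohen–Macaulay, so they extend uniquely.

We get a ring map $K[\mathbb Z^\tau]\to R_N[x_\tau^{-1}]$ that becomes an isomorphism modulo $\mathfrak p_\tau$. So $T=\operatorname{Frac}K[\mathbb Z^\tau]$ is a coefficient field of $L$, and $L=T+\mathfrak p_\tau L$.

Sum the maps $\operatorname{Tr}_\tau$ over the summands of (3.1) for the ring $R_N[x_\tau^{-1}]$, and tensor with $T$ over $K[\mathbb Z^\tau]$. On a module of $\mathfrak p_\tau$-power torsion, this tensor product is localization at $\mathfrak p_\tau$. We obtain a $T[t]$-linear map
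$$\operatorname{res}:H^c_{\mathfrak p_\tau}(L)\to T[t]/t^N,\qquad \operatorname{res}(h\eta)=\operatorname{Tr}_\tau(h)\quad(h\in R_N).$$

**Verification of $(*)$.** By Lemma 2.2(b), every exponent of $\operatorname{Tr}_\tau(\vartheta_p)$ lies in $\mathfrak c$. Since $p\notin\mathbb Z^\tau$, Lemma 2.2(a) gives $\operatorname{Tr}_\tau(\vartheta_p)=0$. On the other hand, Lemma 2.2(a) and Proposition 4.2 show that the $w^r$-coefficient of $\operatorname{Tr}_\tau(\vartheta_p\vartheta_q)$ is $\Delta_\tau(\chi)t^d\ne0$.

Suppose $(*)$ fails. Then $L\eta=T\eta+tL\eta$, so $L\eta=T[t]\eta$. Write $\vartheta_p\eta=h\eta$ with $h\in T[t]/t^N$. Applying $\operatorname{res}$ gives $h=0$. Therefore
$$\operatorname{Tr}_\tau(\vartheta_p\vartheta_q)=\operatorname{res}(\vartheta_q\vartheta_p\eta)=0,$$
a contradiction. ∎

## 6. Proof of Theorem B(2)

We realize the trace as a residue of a volume form. We then move that form, within its de Rham class, into a prescribed ideal.

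For schemes of finite type over $K[[t,x]]$ we use the differentials of [dFEM, Appendix A], for which $\Omega^1_{K[[t,x]]}$ is free on $dt$ and the $dx_i$. On regular schemes they are locally free, satisfy the Jacobian criterion, and their top exterior power is the dualizing sheaf.

### 6.1. The residue

Fix a facet $\sigma=\{1,\dots,n\}$ and a point of its cone lying on no rational hyperplane. The charts at this point give $\epsilon:R\to K[w^{\pm1}][[t]]$. By Lemma 2.2(a), $\operatorname{Tr}(h)$ is the $w^0$-coefficient of $\epsilon(h)$.

The elements $\epsilon(x_i)-w_i$ for $i\in\sigma$, and $\epsilon(x_i)$ for $i\notin\sigma$, are divisible by $t$. Taylor's formula therefore extends $\epsilon$ to a homomorphism
$$\epsilon:S\to K[[w]][w_1^{-1},\dots,w_n^{-1}][[t]]\subset\mathcal F:=K((w_1))\cdots((w_n))((t)),$$
which obeys the chain rule. Its kernel is a prime strictly contained in the height-one prime $\mathfrak p_\sigma$. Since $S$ is a domain, $\epsilon$ is injective.

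Extend $\operatorname{Tr}$ to $S$ as the $w^0$-coefficient. Modulo $t^N$, Taylor's formula involves only finitely many derivatives, multiplied by fixed Laurent polynomials. So $\operatorname{Tr}:S\to K[[t]]$ is $\mathfrak m$-adically continuous. Also, $R\to S$ is injective, because it is injective modulo $t$. It now suffices to prove:
$$\text{for every nonzero } f\in S \text{ there is } h\in S \text{ with }\operatorname{Tr}(fh)\ne0.\tag{6.1}$$

Put $d\log w=\bigwedge_i dw_i/w_i$. The image under $\epsilon$ of a rational $(n+1)$-form $\alpha$ on $\operatorname{Spec}S$ is $A\,\frac{dt}{t}\wedge d\log w$ for some $A\in\mathcal F$. Let $\operatorname{Res}\alpha\in K$ be the constant term of $A$. This functional kills exact forms, because the images of $t\partial_t$ and $w_i\partial_{w_i}$ have zero constant term.

### 6.2. The volume form

**Lemma 6.1.** *There is $\Omega\in\omega_S$ whose image under $\epsilon$ is $dt\wedge d\log w$.*

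*Proof.* On each chart define an $n$-ary bracket by
$$dh_1\wedge\dots\wedge dh_n=\{h_1,\dots,h_n\}\,d\log w.$$
Here differentials are taken over $O_N$, and the sign of $d\log w$ is given by the orientation. We take the orientation to agree with the ordering of $\sigma$ fixed above.

The transformations (G3)(i) preserve $d\log w$. On the ring in (G3)(ii), use the bracket
$$\pm\Big(\prod_{j\in\rho}w_j\Big)\det\frac{\partial(h_1,\dots,h_n,\ ZZ'-t^\kappa h)}{\partial((w_j)_{j\in\rho},Z,Z')}.$$
With the appropriate sign, it restricts to the brackets on both adjacent charts, since their facets induce opposite orientations on $\rho$. So the brackets glue outside codimension two. They extend to the Cohen–Macaulay rings $R_N$, and hence to $R$.

For each $n$-element subset $J\subset I$, with a chosen ordering, let $b_J\in R$ be the bracket of the $x_i$, $i\in J$. Let $dx_J$ be the wedge product of their differentials. If $J$ is a facet, then $b_J\equiv\pm x_J\pmod t$.

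Put $\Omega=dt\wedge dx_\sigma/b_\sigma$. It has the required image. Rational top forms make up a one-dimensional space over $\operatorname{Frac}S$, so
$$dt\wedge dx_J=b_J\Omega\quad\text{for all }J.$$
As $S$ is normal, it remains to show that no height-one prime $\mathfrak q$ contains $\mathfrak b=(b_J)_J$.

Suppose one does, and let $\mathfrak p$ be minimal over $\mathfrak q+(t)$. It has height at most $2$ and contains $t$ and all facet monomials. So $\mathfrak p=\mathfrak p_\rho$ for a ridge $\rho$, and its height is exactly $2$.

Take $N=\kappa+1$ in (G3)(ii). By the Leibniz rule, all brackets in $R_N[x_\rho^{-1}]$ lie in the ideal generated by $\mathfrak b$. The bracket of $(w_j)_{j\in\rho}$ and $Z$ is a unit times $Z$. Thus $t^\kappa\in\mathfrak bS_{\mathfrak p}+t^{\kappa+1}S_{\mathfrak p}$, and so $t^\kappa\in\mathfrak bS_{\mathfrak p}$. It follows that $t\in\mathfrak q$ and $\mathfrak q=\mathfrak p$, a contradiction. ∎

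### 6.3. Moving the form into an ideal

We prove (6.1). Choose a nonzero $g\in S$ such that $S[g^{-1}]$ is regular and $g\,\omega_S\subset fS\,\Omega$.

Take a resolution of $\operatorname{Spec}S$ that is the blow-up of an ideal cosupported in $V(g)$, and on which $E=(\operatorname{div}g)_{\rm red}$ has simple normal crossings. There is an effective divisor $G_0$ supported on $E$ with $-G_0$ relatively ample. Let $X$ be the open part $t\ne0$ of this resolution, and restrict the divisors to $X$.

By Theorem B(1) and Lemma 6.1,
$$\Omega/t\in H^0(X,\omega_X),\qquad \operatorname{Res}(\Omega/t)=1.$$

For a divisor $G\ge E$ supported on $E$, let $\mathcal C_G=\Omega_X^\bullet(\log E)(-G)$, with the exterior derivative. The inclusion $\mathcal C_G\subset\mathcal C_E$ is a quasi-isomorphism. We recall the standard proof, which goes back to Deligne (see [EV, §2]).

Let $E_1=\{y_1=0\}$ be a component of $E$. Extend local equations for the components of $E$ to functions whose differentials form a basis of $\Omega^1_X$. Let $\iota$ be contraction with $y_1\partial_{y_1}$. On $\mathcal C_G/\mathcal C_{G+E_1}$, the operator $d\iota+\iota d$ is multiplication by the positive integer $\operatorname{mult}_{E_1}G$. So this quotient is acyclic, and the assertion follows by induction on $G$.

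Take $G=j(G_0+\operatorname{div}g)$ with $j\gg0$. The base $\operatorname{Spec}S[t^{-1}]$ is affine, so Serre vanishing shows that the terms of $\mathcal C_G$ have no higher cohomology. Every class in $\mathbb H^{n+1}(X,\mathcal C_E)$ is therefore represented by a global section of $\omega_X(E-G)$.

The top term of $\mathcal C_E$ is $\omega_X$, so $\Omega/t$ defines such a class. Represent it by
$$\alpha\in H^0(X,\omega_X(E-G))\subset g\,H^0(X,\omega_X)\subset fS[t^{-1}]\,\Omega.$$
At the generic point of $X$, the difference $\alpha-\Omega/t$ is exact. Hence $\operatorname{Res}\alpha=1$.

Write $\alpha=t^{-e}fh\,\Omega$ with $h\in S$ and $e\ge1$. Then the coefficient of $t^{e-1}$ in $\operatorname{Tr}(fh)$ is $1$. This proves (6.1) and Theorem B. ∎

## 7. Proofs of Theorem A and Corollary C

Let $(Y,D)$ be any maximal pair, with simplicial toric blow-up $\nu:\tilde Y\to Y$. Choose an ample divisor $H$ on $Y$ and an effective exceptional divisor $E$, supported on $\tilde D$, such that $\tilde H=\nu^*H-E$ is ample. All structure constants below are those of $\tilde Y$.

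**Existence.** Put
$$\vartheta_p*\vartheta_q=\sum_{r,\beta}N^\beta_{pqr}z^{\nu_*\beta}\vartheta_r.$$
Fix $p$, $q$ and $\gamma=\nu_*\beta$. By (2.1),
$$(\nu^*D)(r)=(\nu^*D)(p)+(\nu^*D)(q)-D\cdot\gamma.$$
All coefficients of $\nu^*D$ along $\tilde D$ are positive, so only finitely many $r$ occur. For each of them, (2.1) determines $E\cdot\beta$, and hence $\tilde H\cdot\beta$. So only finitely many $\beta$ occur.

Thus $*$ is well defined on $\mathcal A$. By (G1), it is commutative and associative, has unit $\vartheta_0$, and satisfies (1.1).

**Nondegeneracy.** Let $K=\operatorname{Frac}k[N_1(Y)]$ and $\chi(\beta)=z^{\nu_*\beta}$. Since $\Delta$ is nonzero with nonnegative coefficients, $\Delta(\chi)\ne0$. So Theorem B applies to the ring $R$ of $(\tilde Y,\tilde H,\chi)$.

Consider the continuous injection $\jmath:k[[\mathrm{NE}(Y)]]\to K[[t]]$ given by $z^\gamma\mapsto z^\gamma t^{H\cdot\gamma}$. By (2.1),
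$$\operatorname{Tr}(\vartheta_p\vartheta_q)=t^{-E(p)-E(q)}\,\jmath\langle\vartheta_p,\vartheta_q\rangle.$$
For $f=\sum a_p\vartheta_p\in\mathcal A$, put $f'=\sum\jmath(a_p)t^{E(p)}\vartheta_p$. This converges in $R$, because $E(p)\ge0$. Moreover,
$$\operatorname{Tr}(f'\vartheta_q)=t^{-E(q)}\jmath\langle f,\vartheta_q\rangle.$$
If all the $\langle f,\vartheta_q\rangle$ vanish, then $f'=0$ by Theorem B(2), so $f=0$.

**Uniqueness.** Any continuous bilinear product satisfying (1.1) for $s=2,3$ has
$$\langle\vartheta_p*\vartheta_q,\vartheta_r\rangle=\langle\vartheta_p,\vartheta_q,\vartheta_r\rangle.$$
By nondegeneracy, this determines $\vartheta_p*\vartheta_q$.

**Polynomiality.** Under the hypothesis of (3), we can choose $\tilde Y$ to carry an ample divisor $W$ supported on $\tilde D$ with all coefficients positive. Then (2.1) gives
$$W\cdot\beta+W(r)=W(p)+W(q).\tag{7.1}$$
This leaves finitely many pairs $(\beta,r)$. Theorem A is proved. ∎

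*Proof of Corollary C.* Apply Theorem B to $(\tilde Y,W,\chi\circ\nu_*)$. The polynomial $\nu_*\Delta$ is nonzero with nonnegative coefficients. So it is nonzero at general $\chi$ and at $\chi=1$.

By (7.1), $R'=\bigoplus_pk[t]\vartheta_p$ is a positively graded ring, with $\deg t=1$ and $\deg\vartheta_p=W(p)$. It is generated by $t$ and the $x_i$, and its completion at the vertex is $S$. Hence $\operatorname{Spec}R'$ is normal and Gorenstein with rational singularities at the vertex. These conditions are open and $\mathbb G_m$-invariant, so they hold everywhere.

Since $\operatorname{Spec}R'[t^{-1}]\cong X_\chi\times\mathbb G_m$, the fibre $X_\chi$ is a normal variety with rational Gorenstein singularities, and these are canonical. Finally, $\operatorname{Tr}(\vartheta_p\vartheta_q)$ in $R'$ is $t^{W(p)+W(q)}$ times the corresponding trace on $X_\chi$. So Theorem B(2) gives nondegeneracy on $X_\chi$. ∎
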